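\documentclass{scrartcl}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\per}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Gres}{\Gamma^{\mathrm{res}}}
\newcommand{\Greg}{\Gamma^{\mathrm{reg}}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Taylor columns and inertial-wave cones in viscous flow past a body in a rotating liquid}
\author{Claude}
\date{Autonomous unpublished manuscript}
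\maketitle

\begin{abstract}
We determine the far field of steady and time-periodic Navier--Stokes flow past a body in an unbounded, uniformly rotating liquid, for data of arbitrary size. Every weak solution with finite Dirichlet integral and zero flux is shown to have finite kinetic energy. In particular, the Liouville problem for steady solutions in $\R^3$ has an affirmative answer for every nonzero angular velocity. Steady solutions, and time-periodic solutions that obey a Serrin-type condition near infinity, are asymptotic to the fundamental solution applied to the net force. If the body moves along the axis of rotation, the leading term is a Taylor column of width $|x_3|^{1/3}$ and strength $|x_3|^{-1}$, as strong upstream as downstream. If the body does not translate, each harmonic below the Coriolis frequency is radiated along a cone, with amplitude $|x|^{-4/3}$ and an explicit self-similar profile.
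\end{abstract}

\section{Introduction}

Let a viscous incompressible liquid fill the exterior $\Omega$ of a body $\mathscr B\subset\R^3$ and rotate rigidly about the $x_3$-axis at large distances. Relative to the rotating frame, $\mathscr B$ translates with a constant velocity $b\in\R^3$, possibly zero. We choose the units of length and time so that the kinematic viscosity and twice the angular velocity both equal one. In coordinates that move with $\mathscr B$, the velocity $u$ relative to the rotating frame and the reduced pressure $p$ satisfy
\begin{equation}\label{sys}
\left\{\begin{aligned}
\partial_tu-\Delta u-b\cdot\nabla u+e_3\wedge u+u\cdot\nabla u+\nabla p&=0&&\text{in }\T\times\Omega,\\
\Div u&=0&&\text{in }\T\times\Omega,\\
u&=u_*&&\text{on }\T\times\partial\Omega,\\
u&\to0&&\text{as }|x|\to\infty.
\end{aligned}\right.
\end{equation}
Here $\T=\R/\per\Z$, so the flow is time-periodic with period $\per$; steady flows are a special case. The Reynolds and Taylor numbers are encoded in $b$, $u_*$ and the size of $\mathscr B$, none of which will be assumed small.

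Since the experiments of \textsc{Taylor} \cite{Taylor}, it has been known that a body moving along the axis is accompanied by a long column of liquid; see also \cite{Maxworthy}. \textsc{Childress} \cite{Childress} and \textsc{Moore} and \textsc{Saffman} \cite{MooreSaffman} computed the viscous structure of this column from linearized equations. The extent to which the liquid far ahead of the body is disturbed is the classical question of upstream influence \cite{Long,Benjamin}. An oscillating body, in turn, emits inertial waves along cones \cite{Greenspan}, whose cross-section is described in linear theory by the similarity solutions of \cite{MooreSaffman,ThomasStevenson}. The problem treated here is whether the solutions of the nonlinear system \eqref{sys} have this structure.

Without the Coriolis force, the corresponding theory is well developed when $b\neq0$. \textsc{Babenko} \cite{Babenko} showed that every steady solution with finite Dirichlet integral behaves like the Oseen fundamental solution; see \cite[Chapter X]{Galdi}. Time-periodic counterparts are due to \textsc{Galdi} and \textsc{Kyed} \cite{GaldiKyed}, \textsc{Eiter} \cite{Eiter}, and \textsc{Eiter} and \textsc{Galdi} \cite{EiterGaldi}. When $b=0$, an asymptotic profile is known for small solutions \cite{KorolevSverak}. To our knowledge, it is still open whether a steady solution in $\R^3$ that has finite Dirichlet integral and vanishes at infinity must be zero.

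With the Coriolis force, the closest rigorous results we know are perturbative. \textsc{Konieczny} and \textsc{Yoneda} \cite{KoniecznyYoneda} constructed steady solutions in $\R^3$, and \textsc{Iwabuchi} and \textsc{Takada} \cite{IwabuchiTakada} time-periodic ones, for forces that are small in a sense depending on the rotation. \textsc{Dalibard} and \textsc{G\'erard-Varet} \cite{DalibardGV} studied small steady flows above a rough wall, where the length scale $x_3^{1/3}$ also appears. We are not aware of any result on the far field of \eqref{sys} for general data.

We solve this problem in the class of weak solutions with zero flux. For every $b$ and every $\per$, such a solution has finite kinetic energy. This contrasts with \textsc{Finn}'s theorem \cite{Finn} for a non-rotating liquid, and it yields a Liouville theorem that includes the case $b=0$. We then identify the leading term at infinity. For instance, if $\mathscr B$ translates steadily and rigidly with velocity $b=\lambda e_3\ne0$, then \emph{every} weak solution satisfies
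\begin{equation}\label{upstream}
u_3(0,0,x_3)=\frac{\|\nabla u\|_{L^2(\Omega)}^2}{12\pi\lambda\,|x_3|}+O(|x_3|^{-4/3})\qquad\text{as }x_3\to\pm\infty .
\end{equation}
Thus the column reaches infinitely far upstream at all Reynolds and Taylor numbers. The column and beam profiles that we obtain are of the type found in the linear theories cited above. Our contribution is the proof that they govern the nonlinear problem.

The method is taken from \textsc{Eiter} and \textsc{Galdi} \cite{EiterGaldi}, who build on \textsc{Deuring} and \textsc{Galdi} \cite{DeuringGaldi}. One splits the time-periodic fundamental solution into a slowly and a rapidly decaying part, and writes the given solution as a fixed point of a convolution map on the exterior of a large ball. The radius of the ball replaces smallness of the data. The fixed point exists in a class with the expected decay, and it is unique in a larger class known to contain the solution.

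Two things change in the rotating case. First, the slowly decaying part comprises not only the time average but all harmonics up to the Coriolis frequency. Second, no pointwise estimate is available as a starting point. We obtain the larger class from the observation that the symbol of the linearized operator is smaller than $\kappa^2$ only on a set of measure $O(\kappa^5)$. At large scales this operator therefore acts like the Laplacian in five dimensions, and a finite Dirichlet integral becomes a subcritical condition.

Section \ref{sec:not} fixes the notation, and Section \ref{sec:main} states the results. The fundamental solution is analyzed in Section \ref{sec:fs}. In Section \ref{sec:reg} we prove that weak solutions have finite energy and discuss their boundedness. Section \ref{sec:fp} treats the fixed-point equation, and Section \ref{sec:end} completes the proofs.

\section{Notation}\label{sec:not}

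We set $B_R=\{|x|<R\}$, $B^R=\{|x|>R\}$, $G=\T\times\R^3$ and $G_R=\T\times B^R$. The horizontal part of $x$ is $x_h=(x_1,x_2,0)$, and
\[
\varrho(x)=|x_h|+|x_3|^{1/3}.
\]
This function satisfies the triangle inequality, and $\{\varrho<R\}$ has measure $cR^5$. We write $(v\otimes w)_{ij}=v_iw_j$ and $T:\nabla\varphi=T_{ij}\partial_j\varphi_i$.

The torus $\T$ carries the normalized measure. With $\eta_k=2\pi k/\per$, the Fourier coefficients of a function or distribution $h$ on $\T$ are $h^k=\int_\T he^{-i\eta_kt}\dd t$. The finite set
\[
\K=\{k\in\Z:\ |\eta_k|\le1\}
\]
labels the \emph{resonant} harmonics. The spatial Fourier transform is $\hat h(\xi)=\int he^{-ix\cdot\xi}\dd x$, with inverse $\mathscr F^{-1}$, and $\theta=\xi/|\xi|$. Convolutions of time-dependent functions are taken over $G$.

The notation $A\lesssim B$ means $A\le CB$, with $C$ independent of the running variables. In statements about a solution, $C$ may depend on that solution. Pointwise estimates of solutions hold almost everywhere and uniformly in $t$.

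We use the following standard facts, which follow from dyadic decomposition and integration by parts. If $|\partial^\beta\sigma|\lesssim|\xi|^{s-|\beta|}$ for all $\beta$, with $s>-3$, then $|\mathscr F^{-1}\sigma|\lesssim|x|^{-3-s}$. Likewise, for $s>-5$,
\begin{equation}\label{aniso}
|\partial^\beta\sigma|\lesssim\varrho(\xi)^{s-\beta_1-\beta_2-3\beta_3}\ \text{ for all }\beta
\quad\Longrightarrow\quad|\mathscr F^{-1}\sigma|\lesssim\varrho(x)^{-5-s}.
\end{equation}
In both cases $\mathscr F^{-1}\sigma$ is bounded if $\sigma$ has compact support. If $\sigma$ vanishes near the origin, then $\mathscr F^{-1}\sigma$ and its derivatives decay faster than any power at infinity.

\section{Main results}\label{sec:main}

Throughout, $\Omega$ is an exterior Lipschitz domain with outer unit normal $\mathrm n$, or $\Omega=\R^3$.

\begin{defn}\label{def}
A real vector field $u$ is a \emph{weak solution} to \eqref{sys} if
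\begin{enumerate}
\item[i.] $\nabla u\in L^2(\T\times\Omega)$, $u\in L^2(\T;L^6(\Omega))$, and $u\in L^\infty(\T;L^2(\Omega\cap B_R))$ for all $R$;
\item[ii.] $\Div u=0$, and the trace $u_*$ of $u$ satisfies $\int_{\partial\Omega}u_*\cdot\mathrm n\dd S=0$ for a.e.\ $t$;
\item[iii.] for every solenoidal $\varphi\in C_0^\infty(\Omega)$, the distribution
\[
\langle\mathcal Nu,\varphi\rangle:=\frac{\mathrm d}{\mathrm dt}\int_\Omega u\cdot\varphi\dd x+\int_\Omega\big[(e_3\wedge u)\cdot\varphi+\big(\nabla u+u\otimes(b-u)\big):\nabla\varphi\big]\dd x
\]
vanishes on $\T$.
\end{enumerate}
\end{defn}

In the steady case this is Leray's class. Since the Coriolis force does no work, Leray's construction \cite[Section X.4]{Galdi} provides such a solution for arbitrary $b$ when $u_*=b$. We do not use this fact. For the asymptotic results we require
\begin{equation}\label{serrin}
u\in L^r(G_R)\quad\text{for some }R>0\text{ and some }r\in(5,\infty].
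\end{equation}
\emph{Every steady weak solution satisfies \eqref{serrin}, with $r=6$.}

For $e\in\R^3$ let $\varphi\in C_0^\infty(\R^3)$ be solenoidal and equal to $e$ near $\mathscr B$. By iii, the formula $\mathcal F\cdot e=\langle\mathcal Nu,\varphi\rangle$ defines a vector-valued distribution $\mathcal F$ on $\T$ that does not depend on $\varphi$. For smooth solutions, $\mathcal F$ is the force exerted by the body on the liquid, including the momentum flux through $\partial\Omega$. We call
\begin{equation}\label{force}
F=\mathcal F-\Big(\frac{\mathrm d}{\mathrm dt}+e_3\wedge\Big)\int_{\partial\Omega}x\,(u_*\cdot\mathrm n)\dd S
\end{equation}
the \emph{net force}. If $u_*=b$, then $F=\mathcal F+|\mathscr B|\,e_3\wedge b$.

We next introduce the classical helical projections \cite{Greenspan} and the associated symbols,
\begin{equation}\label{symbol}
\begin{gathered}
P_\pm(\theta)w=\tfrac12\big(w-(\theta\cdot w)\theta\mp i\,\theta\wedge w\big),\qquad
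a_\pm(\xi)=|\xi|^2+i(\pm\theta_3-b\cdot\xi),\\
m_\eta(\xi)=\sum_\pm\frac{P_\pm(\theta)}{a_\pm(\xi)+i\eta},\qquad \Gamma_\eta=\mathscr F^{-1}m_\eta .
\end{gathered}
\end{equation}
Then $\Gamma_\eta$ is the fundamental solution of the linearization of \eqref{sys} at frequency $\eta$; see Section \ref{sec:fs}.

\begin{thm}\label{thm:general}
Let $b\in\R^3$ and $\per>0$, and let $u$ be a weak solution.
\begin{enumerate}
\item[(a)] We have $u\in L^2(\T\times\Omega)$.
\item[(b)] Assume \eqref{serrin}, and set $W(t,x)=\sum_{k\in\K}e^{i\eta_kt}\,\Gamma_{\eta_k}(x)F^k$. For all large $|x|$ and $R$,
\begin{align}
|u(t,x)|&\lesssim|x|^{-1},&\|u\|_{L^2(G_R)}&\lesssim R^{-1/6},\label{decay}\\
|(u-W)(t,x)|&\lesssim|x|^{-7/6},&\|u-W\|_{L^2(G_R)}&\lesssim R^{-1/2}.\label{rem}
\end{align}
If $F^k\ne0$ for some $k$ with $|\eta_k|<1$, then $\|W\|_{L^2(G_R)}\gtrsim R^{-1/6}$ for large $R$.
\end{enumerate}
\end{thm}

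\begin{cor}\label{cor:liouville}
Let $\Omega=\R^3$ and $b\in\R^3$. Every steady weak solution is zero. So is every time-periodic weak solution that belongs to $L^r(G)$ for some $r\in[4,\infty]$.
\end{cor}

To describe the Taylor column, let $\Gamma^*=\mathscr F^{-1}m^*$, where
\[
m^*(\xi)w=\frac{|\xi_h|^2\big(|\xi_h|^2w-(\xi_h\cdot w)\xi_h\big)-\xi_3\,\xi_h\wedge w}{|\xi_h|^6+\xi_3^2}.
\]
Integration in $\xi_3$ gives, for $x_3\neq0$,
\[
\Gamma^*(x)w=\frac1{8\pi^2}\int_{\R^2}e^{ix_h\cdot\xi_h-|\xi_h|^3|x_3|}\Big[|\xi_h|w-\frac{\xi_h\cdot w}{|\xi_h|}\,\xi_h-i\sgn(x_3)\,\xi_h\wedge w\Big]\dd\xi_h .
\]
In particular, for $s>0$,
\begin{equation}\label{axis}
\Gamma^*(sx_1,sx_2,s^3x_3)=s^{-3}\Gamma^*(x),\qquad
\Gamma^*(0,0,x_3)=\frac{\operatorname{diag}(\frac12,\frac12,1)}{12\pi|x_3|}.
\end{equation}

\begin{thm}\label{thm:column}
Let $b=\lambda e_3$ with $\lambda\in\R$, and let $u$ be a weak solution satisfying \eqref{serrin}. Its time average $u^0$ obeys
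\begin{equation}\label{col1}
u^0(x)=\Gamma^*(x)F^0+O(|x|^{-4/3}).
\end{equation}
If $u$ is steady or, more generally, if $\per<2\pi$, then
\begin{equation}\label{col2}
u^0(x)=\Gamma^*(x)F^0+O(\varrho(x)^{-4}),\qquad u(t,x)-u^0(x)=O(|x|^{-3}).
\end{equation}
\end{thm}

\begin{cor}\label{cor:drag}
Let $\Omega\ne\R^3$, and let $u$ be a steady weak solution with $u_*=b\ne0$. Then $F\cdot b=\|\nabla u\|_{L^2(\Omega)}^2>0$, and $\int_{B^R}|u|^2\dd x$ is bounded above and below by positive multiples of $R^{-1/3}$ for large $R$. If $b=\lambda e_3$, then \eqref{upstream} holds.
\end{cor}

Finally, let $\eta=\sin\vartheta$ with $0<\vartheta<\pi/2$. The \emph{wave cone} of frequency $\eta$ is the zero set of
\[
d_\eta(x)=|x_h|\cos\vartheta-|x_3|\sin\vartheta .
\]
For $x_3>0$ and $x_h\ne0$ we set $\nu(x)=\cos\vartheta\,x_h/|x_h|-\sin\vartheta\,e_3$ and
\[
\Lambda_\eta(x)=\frac{e^{-i\pi/4}\,P_+(\nu(x))}{(2\pi)^{3/2}\,(|x|\sin\vartheta\cos\vartheta)^{1/2}}\int_0^\infty\kappa^{3/2}\exp\Big(i\kappa\,d_\eta(x)-\frac{\kappa^3|x|}{\cos\vartheta}\Big)\dd\kappa .
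\]
We extend this function by $\Lambda_\eta(-x)=\Lambda_\eta(x)$. It equals $|x|^{-4/3}$ times a function of the azimuth and of $d_\eta(x)/|x|^{1/3}$.

\begin{thm}\label{thm:cone}
Let $b=0$ and $\eta_k\ne1$ for all $k$, and let $u$ be a weak solution satisfying \eqref{serrin}. If $0<\eta_k<1$ and $L>0$, then
\[
u(t,x)=2\operatorname{Re}\big[e^{i\eta_kt}\Lambda_{\eta_k}(x)F^k\big]+O(|x|^{-3/2})\qquad\text{for }|d_{\eta_k}(x)|\le L|x|^{1/3}.
\]
In directions bounded away from the $x_3$-axis and from all these wave cones, $u=O(|x|^{-3/2})$.
\end{thm}

\begin{rem}
By \eqref{axis}, the rate $|x|^{-1}$ is attained in Theorem \ref{thm:column} whenever $F^0\ne0$. By Lemma \ref{lem:lower} below, the rate $|x|^{-4/3}$ is attained on the $k$-th cone whenever $F^k\ne0$. Remark \ref{rem:examples} shows that all sufficiently small values of these coefficients occur.
\end{rem}

\begin{rem}
One may take for $\Omega$ the exterior of a large ball. The theorems therefore also cover compactly supported forces, several bodies, and bodies that oscillate or deform periodically with constant volume.
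\end{rem}

\begin{rem}
We do not treat a nonzero flux. For genuinely time-dependent flows, \eqref{serrin} is an assumption, as is the analogous condition in \cite{GaldiKyed,EiterGaldi}. For transverse translation, and for the waves emitted when $b\ne0$, we identify the leading term as $W$ but do not reduce it to a similarity profile.
\end{rem}

\section{Time-periodic fundamental solutions}\label{sec:fs}

The maps $P_\pm(\theta)$ are mutually orthogonal projections of $\C^3$. Their sum is the projection $P$ onto $\theta^\perp$, and $\theta\wedge P_\pm w=\pm iP_\pm w$. For $w\perp\theta$ one has $P(e_3\wedge w)=\theta_3\,\theta\wedge w$. Consequently, for $\xi\ne0$ the system
\[
\big(i\eta+|\xi|^2-ib\cdot\xi\big)w+P(e_3\wedge w)=Ph,\qquad\xi\cdot w=0,
\]
has the unique solution $w=m_\eta(\xi)h$. Note that $|m_\eta|\le|\xi|^{-2}$. The time-periodic fundamental solution is $\Gamma=\sum_{k\in\Z}e^{i\eta_kt}\Gamma_{\eta_k}$.

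Fix a radial function $\chi\in C_0^\infty(\R^3)$ that equals one near the origin and is supported in $B_{\kappa_0}$. We choose $\kappa_0\le1$ so small that $\kappa_0|b|\le\frac12$ and $2\kappa_0|b|<|\eta_k|-1$ for all $k\notin\K$. Define
\[
\Gamma^\flat_\eta=\mathscr F^{-1}[\chi m_\eta],\qquad
\Gres=\sum_{k\in\K}e^{i\eta_kt}\,\Gamma^\flat_{\eta_k},\qquad\Greg=\Gamma-\Gres .
\]
The difference $\Gamma_\eta-\Gamma^\flat_\eta$ decays faster than any power, together with its derivatives. We may thus replace $\Gamma_\eta$ by $\Gamma_\eta^\flat$ in $W$, and we do so from now on.

\begin{lem}\label{lem:reg}
For $j\in\{0,1\}$, every multi-index $\alpha$, and $0<t<\per$,
\[
|\partial_t^j\partial_x^\alpha\Greg(t,x)|\lesssim(1+|x|)^{-3-|\alpha|}+1_{B_1}(x)\,(|x|+\sqrt t)^{-3-2j-|\alpha|}.
\]
In particular, $\nabla\Greg\in L^q(G)$ for $1\le q<5/4$.
\end{lem}

\begin{proof}
For $\operatorname{Re}a>0$, the function $E(t,a)=\per e^{-ta}/(1-e^{-\per a})$, $0<t<\per$, has the Fourier coefficients $(a+i\eta_k)^{-1}$. Hence the spatial Fourier transform of $\Greg$ is
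\[
\chi\sum_\pm P_\pm\tilde E(t,a_\pm)+(1-\chi)\sum_\pm P_\pm E(t,a_\pm),\qquad
\tilde E(t,a)=E(t,a)-\sum_{k\in\K}\frac{e^{i\eta_kt}}{a+i\eta_k}.
\]
As a function of $a$, $\tilde E$ has poles only at $-i\eta_k$ with $k\notin\K$. By the choice of $\kappa_0$, the values of $a_\pm$ on $\supp\chi$ stay away from these poles. Moreover, $|\partial^\beta a_\pm|\lesssim|\xi|^{-|\beta|}$ there. So the first term and its time derivative are compactly supported symbols of order zero, uniformly in $t$. This gives the bound $(1+|x|)^{-3-|\alpha|}$.

On $\supp(1-\chi)$ we have $|\partial_\xi^\beta\partial_t^jE(t,a_\pm)|\lesssim|\xi|^{2j-|\beta|}e^{-t|\xi|^2/2}$. The dyadic piece with $|\xi|\sim\kappa$ thus contributes at most $C_N\kappa^{3+2j+|\alpha|}e^{-ct\kappa^2}(1+\kappa|x|)^{-N}$, for any $N$. Summation over $\kappa\gtrsim1$ completes the proof.
\end{proof}

The next lemma expresses the five-dimensional scaling of the resonant part.

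\begin{lem}\label{lem:res}
Let $b\in\R^3$ and $|\eta|\le1$. Then
\begin{equation}\label{mult}
\chi m_\eta\in L^q(\R^3)\ \text{ for }1\le q<\tfrac52,\qquad|\xi|\chi m_\eta\in L^q(\R^3)\ \text{ for }1\le q<5 .
\end{equation}
Moreover, for $2\le q\le\infty$, every $\alpha$ and all $R\ge0$,
\begin{equation}\label{tail}
\|\partial^\alpha\Gamma_\eta^\flat\|_{L^q(B^R)}\lesssim(1+R)^{-1-\frac{|\alpha|}3+\frac5{3q}} .
\end{equation}
\end{lem}

\begin{proof}
Fix a sign. By smooth dyadic partitions of unity, write $\chi P_\pm/(a_\pm+i\eta)=\sum\sigma_{\kappa,\tau}$, where $|\xi|\sim\kappa$ and $|a_\pm+i\eta|\sim\tau$ on $\supp\sigma_{\kappa,\tau}$. Only dyadic numbers with $\kappa^2\lesssim\tau\lesssim1$ occur.

We have $\operatorname{Im}a_\pm=(\pm e_3-|\xi|b)\cdot\theta$, and the vector in parentheses has length at least $\frac12$. A zone of height $h$ on the unit sphere has area at most $2\pi h$. Therefore
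\[
|\supp\sigma_{\kappa,\tau}|\lesssim\kappa^3\tau .
\]
Since $|\partial^\beta a_\pm|\lesssim\kappa^{-|\beta|}$, we also have
\[
|\partial^\beta(\xi^\alpha\sigma_{\kappa,\tau})|\lesssim\kappa^{|\alpha|}\tau^{-1}(\kappa\tau)^{-|\beta|}.
\]
Thus $\sum_\kappa\|\xi^\alpha\sigma_{\kappa,\tau}\|_{L^q}\lesssim\tau^{|\alpha|/2+5/(2q)-1}$, and summation in $\tau$ gives \eqref{mult}.

For $q\ge2$, the Hausdorff--Young inequality yields
\[
\|\partial^\alpha\mathscr F^{-1}\sigma_{\kappa,\tau}\|_{L^q(B^R)}\lesssim\kappa^{|\alpha|+3-3/q}\,\tau^{-1/q}(1+\kappa\tau R)^{-N}.
\]
For large $N$, the sum over $\kappa\lesssim\tau^{1/2}$ is bounded by a multiple of
\[
\tau^{-1/q}\min\{\tau^{1/2},(\tau R)^{-1}\}^{|\alpha|+3-3/q}.
\]
This is a positive power of $\tau$ for $\tau\le R^{-2/3}$, and a negative one for $\tau\ge R^{-2/3}$. Summation in $\tau$ gives \eqref{tail}.
\end{proof}

The exponent for $q=2$ and $\alpha=0$ cannot be improved.

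\begin{lem}\label{lem:lower}
Let $b\in\R^3$, $|\eta|<1$ and $0\ne w\in\C^3$. There is a unit vector $\theta^*$ with $\theta^*_3=-\eta$ and $P_+(\theta^*)w\ne0$. Moreover, $\|\Gamma^\flat_\eta w\|_{L^2(B^R)}\gtrsim R^{-1/6}$ for large $R$.
\end{lem}

\begin{proof}
Suppose that $w-(\theta\cdot w)\theta=i\theta\wedge w$ on the circle $\theta_3=-\eta$. The second harmonics in the azimuth give $w_h=0$. The third component then gives $(1-\eta^2)w_3=0$, a contradiction.

Put $z=\Gamma_\eta^\flat w$. For small $\kappa$, let $E_\kappa$ consist of all $\xi$ with $\kappa\le|\xi|\le2\kappa$, with $\theta$ in a fixed small neighborhood of $\theta^*$, and with $|\eta+\operatorname{Im}a_+|\le\kappa^2$. Then $|E_\kappa|\gtrsim\kappa^5$, and $|P_+(\theta)\hat z(\xi)|\gtrsim\kappa^{-2}$ on $E_\kappa$. Near this set,
\[
\partial_{\xi_3}\operatorname{Im}a_+=(1-\theta_3^2)/|\xi|-b_3\gtrsim\kappa^{-1}.
\]
Let $h=M\kappa^3e_3$ with $M$ large, and let $\kappa$ be small in terms of $M$. The shift by $h$ changes $P_\pm$ by $O(M\kappa^2)$. Hence $|P_+(\theta)\hat z(\xi+h)|\le C(M^{-1}\kappa^{-2}+M)$ on $E_\kappa$. Fixing $M$ large enough, we obtain from Plancherel's theorem that
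\[
\int_{\R^3}\min\{1,|h||x|\}^2|z|^2\dd x\gtrsim\|\hat z(\cdot+h)-\hat z\|_{L^2}^2\gtrsim|h|^{1/3}
\]
for all small $|h|$. By \eqref{tail}, the ball of radius $R=\delta/|h|\ge1$ contributes at most $C\delta^{5/3}|h|^{1/3}$ to the integral. The claim follows by fixing $\delta$ small.
\end{proof}

We now compute the asymptotic form of the resonant kernels in the two cases needed for Theorems \ref{thm:column} and \ref{thm:cone}.

\begin{lem}\label{lem:column}
Let $b=\lambda e_3$. Then $|\Gamma_0^\flat|\lesssim(1+\varrho)^{-3}$, and $|\partial^\alpha\Gamma_0^\flat|\lesssim(1+\varrho)^{-4}$ for $|\alpha|\ge1$. Moreover, $|\Gamma_0^\flat-\Gamma^*|\lesssim\varrho^{-4}$ for $\varrho\ge1$.
\end{lem}

\begin{proof}
With $A=|\xi|^2-i\lambda\xi_3$, formula \eqref{symbol} becomes
\[
m_0(\xi)w=\frac{A\big(|\xi|^2w-(\xi\cdot w)\xi\big)-\xi_3\,\xi\wedge w}{|\xi|^2A^2+\xi_3^2}.
\]
Give $\xi_1,\xi_2,\xi_3$ the weights $1,1,3$. The terms of lowest weight in the numerator and denominator, of weights $4$ and $6$, are the numerator and denominator of $m^*$. The latter denominator is comparable to $\varrho(\xi)^6$. Hence $\chi m_0$ satisfies the hypothesis of \eqref{aniso} with $s=-2$. The symbols $\chi(m_0-m^*)$ and $\xi^\alpha\chi m_0$, $|\alpha|\ge1$, satisfy it with $s=-1$. Finally, $\mathscr F^{-1}[(1-\chi)m^*]$ decays faster than any power.
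\end{proof}

\begin{lem}\label{lem:cone}
Let $b=0$, $0<\eta<1$ and $\gamma,L>0$. For large $r=|x|$,
\begin{enumerate}
\item[(i)] $|\Gamma^\flat_\eta|\lesssim r^{-4/3}$, and $|\partial^\alpha\Gamma_\eta^\flat|\lesssim r^{-5/3}$ for $|\alpha|\ge1$;
\item[(ii)] $|\Gamma^\flat_\eta|\lesssim r^{-5/3}$ if $|d_\eta(x)|\ge\gamma r$;
\item[(iii)] $|\Gamma^\flat_\eta-\Lambda_\eta|\lesssim r^{-5/3}$ if $|d_\eta(x)|\le Lr^{1/3}$.
\end{enumerate}
\end{lem}

\begin{proof}
For integers $j\ge0$ and $s\ge0$, $\psi\in\R$, let
\[
H_j(s,\psi)=\int_0^\infty\chi(\kappa)\,\kappa^je^{i\kappa\psi-s\kappa^3}\dd\kappa .
\]
Then $\partial_\psi H_j=iH_{j+1}$ and $\partial_sH_j=-H_{j+3}$. A dyadic decomposition in $\kappa$ gives
\begin{equation}\label{H}
|H_j(s,\psi)|\lesssim(1+s^{1/3}+|\psi|)^{-j-1}.
\end{equation}
We write $\xi=\kappa\theta$ and $(a_\pm+i\eta)^{-1}=\kappa\int_0^\infty e^{-\kappa s(a_\pm+i\eta)}\dd s$. Fubini's theorem yields
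\[
\partial^\alpha\Gamma_\eta^\flat(x)=\frac1{(2\pi)^3}\sum_\pm\int_0^\infty\!\!\int_{S^2}Z_\pm(\theta)\,H_j(s,y\cdot\theta-\eta s)\dd\theta\dd s,
\]
where $j=3+|\alpha|$, $Z_\pm=(i\theta)^\alpha P_\pm(\theta)$ and $y=x\mp se_3$.

If $|y|\le\eta s/2$, then $s\gtrsim r$ and the integrand is $O(s^{-4})$. This range contributes $O(r^{-3})$. In the remaining range, $|y|\gtrsim r+s$. There we integrate over the circles $\theta\cdot y/|y|=\mu$. This turns $Z_\pm$ into a polynomial in $\mu$ with bounded coefficients, whose value at $\mu=1$ is $2\pi Z_\pm(y/|y|)$. We then integrate by parts once in $\mu\in[-1,1]$. By \eqref{H}, the new integral is $O(|y|^{-2}(1+s)^{-2/3})$, and the boundary term at $\mu=-1$ is $O((r+s)^{-4})$. After integration in $s$, both are $O(r^{-5/3})$. Thus
\begin{equation}\label{conerep}
\partial^\alpha\Gamma_\eta^\flat(x)=\frac1{4\pi^2i}\sum_\pm\int_{\{s>0:\,|y|>\eta s/2\}}\frac{Z_\pm(y/|y|)}{|y|}\,H_{j-1}(s,\psi_\pm(s))\dd s+O(r^{-5/3}),
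\end{equation}
with $\psi_\pm(s)=|x\mp se_3|-\eta s$.

Any set on which $|\psi_\pm|\gtrsim r+s$ contributes $O(r^{-3})$ to \eqref{conerep}. Since $\psi_\pm\ge r-2s$ and $\psi_\pm\ge(1-\eta)s-r$, only an interval $I=[cr,Cr]$ remains. The function $\psi_\pm$ is convex, with
\[
\psi_\pm'=\mp y_3/|y|-\eta,\qquad\psi_\pm''=|y_h|^2/|y|^3 .
\]

(i) On the subinterval of $I$ where $|\psi_\pm'|\le(1-\eta)/2$, we have $\psi_\pm''\gtrsim1/r$. Hence
\begin{equation}\label{sublevel}
|\{s\in I:|\psi_\pm(s)|\le\tau\}|\lesssim(r\tau)^{1/2}\qquad\text{for all }\tau>0 .
\end{equation}
By \eqref{H}, the integral over $I$ is at most $Cr^{-1}\sum\tau^{-j}(r\tau)^{1/2}$, summed over dyadic $\tau\ge r^{1/3}$. This is $O(r^{-(j+1)/3})$.

(ii) Suppose $s\in I$ and $|\psi_\pm'(s)|\le\varepsilon$. Then $y/|y|$ is within $C\varepsilon$ of $\cos\vartheta\,x_h/|x_h|\mp\sin\vartheta\,e_3$, so
\[
\psi_\pm(s)=|x_h|\cos\vartheta\mp x_3\sin\vartheta+O(\varepsilon r).
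\]
For either sign, the main term has modulus at least $|d_\eta(x)|\ge\gamma r$. For small $\varepsilon$ it follows that $|\psi_\pm'|>\varepsilon$ wherever $|\psi_\pm|\le\gamma r/2$. So the right-hand side of \eqref{sublevel} can be replaced by $\tau$, and the integral is $O(r^{-5/3})$.

(iii) Since $m_\eta$ is even, we may assume $x_3>0$. Then $\psi_-\ge x_3+(1-\eta)s\gtrsim r+s$, and only the upper sign matters. The function $\psi_+$ attains its minimum $d=d_\eta(x)$ at $s_*=x_3+|x_h|\tan\vartheta$. At this point $y=\ell\,\nu(x)$ with $\ell=|x_h|/\cos\vartheta$, and $\psi_+''=\cos^2\vartheta/\ell$. Also,
\begin{equation}\label{star}
s_*=r/\cos\vartheta+O(r^{1/3}),\qquad\ell=r\tan\vartheta+O(r^{1/3}).
\end{equation}
Write $s=s_*+\zeta$, and fix a small $c>0$. For $|\zeta|\ge cr$, convexity gives $\psi_+\gtrsim r+s$. For $|\zeta|\le cr$,
\[
\psi_+(s)=\psi^*(\zeta)+O(|\zeta|^3r^{-2}),\qquad\psi^*(\zeta)=d+\frac{\zeta^2\cos^2\vartheta}{2\ell}.
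\]
On the segment from $(s,\psi_+(s))$ to $(s_*,\psi^*(\zeta))$ we have $|H_j|\lesssim D^{-j-1}$, where $D=r^{1/3}+\zeta^2/r$. We replace the integrand of \eqref{conerep} by $\ell^{-1}P_+(\nu)H_2(s_*,\psi^*(\zeta))$. The error is at most
\[
\frac Cr\int_\R\Big(\frac{|\zeta|}{rD^3}+\frac{|\zeta|}{D^6}+\frac{|\zeta|^3}{r^2D^4}\Big)\dd\zeta\lesssim r^{-5/3}.
\]
Extending the integration to all $\zeta\in\R$ costs $O(r^{-3})$. By Fresnel's integral, justified with a Gaussian convergence factor,
\[
\int_\R H_2(s_*,\psi^*(\zeta))\dd\zeta=\frac{e^{i\pi/4}\sqrt{2\pi\ell}}{\cos\vartheta}\int_0^\infty\chi(\kappa)\,\kappa^{3/2}e^{i\kappa d-s_*\kappa^3}\dd\kappa .
\]
Omitting $\chi$ causes an exponentially small error, and inserting \eqref{star} causes an error $O(r^{-2})$. The result is $\Lambda_\eta(x)$.
\end{proof}

\section{Summability and regularity results}\label{sec:reg}

We first pass to the whole space. On a spherical shell there is a linear Bogovski\u\i\ operator $\mathbb B$ with $\Div\mathbb Bh=h$ whenever $\int h=0$. It is bounded from $H^l_0$ to $H_0^{l+1}$ for all $l\ge0$, and it preserves $C_0^\infty$; see \cite[Section III.3]{Galdi}. We extend it to functions with nonzero mean by first subtracting a multiple of a fixed bump function.

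Fix $R_0\ge1$ with $\mathscr B\subset B_{R_0}$. Let $\phi_1\in C_0^\infty(B_{2R_0})$ equal one near $\overline{B_{R_0}}$, and let $\phi_2\in C_0^\infty(B_{4R_0})$ equal one near $\overline{B_{3R_0}}$. With $\mathbb B$ taken on the corresponding shells, set
\[
v=(1-\phi_1)u+\mathbb B(u\cdot\nabla\phi_1),\qquad\mathcal E\varphi=\phi_2\varphi-\mathbb B(\varphi\cdot\nabla\phi_2),
\]
where $v=0$ in $B_{R_0}$. Because the flux vanishes, $v$ is solenoidal. It has the properties in Definition \ref{def}.i on $\R^3$, and $v=u$ in $G_{2R_0}$. Define a distribution $g$ on $G$ by
\[
\langle g,\varphi\rangle=\langle\mathcal Nv,\mathcal E\varphi\rangle,\qquad\varphi\in C^\infty(\R^3)^3,
\]
where $\mathcal N$ is now taken over $\R^3$. Moving all spatial derivatives onto $\mathcal E\varphi$, we see that
\begin{equation}\label{g}
g=\partial_tg_1+g_2,\qquad g_1,g_2\in L^\infty\big(\T;H^4(B_{4R_0})'\big).
\end{equation}

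\begin{lem}\label{lem:fourier}
We have $\langle g,e\rangle=F\cdot e$ for $e\in\R^3$. For all $k\in\Z$ and a.e.\ $\xi$,
\begin{equation}\label{fourier}
\widehat{v^k}=m_{\eta_k}\big[\widehat{g^k}-\widehat{(v\cdot\nabla v)^k}\big].
\end{equation}
\end{lem}

\begin{proof}
The field $\mathcal Ee$ is solenoidal and equals $e$ in $B_{3R_0}$. By the divergence theorem,
\[
\int_{B_{2R_0}}v\dd x-\int_{\Omega\cap B_{2R_0}}u\dd x=-\int_{\partial\Omega}x\,(u_*\cdot\mathrm n)\dd S .
\]
Comparison with \eqref{force} gives the first claim.

If $\varphi\in C_0^\infty(\R^3)^3$ is solenoidal, then $\varphi-\mathcal E\varphi$ is solenoidal and vanishes in $B_{3R_0}$. Hence $\langle\mathcal Nv-g,\varphi\rangle=0$, so $(\mathcal Nv-g)^k$ is curl-free. All its terms have locally integrable Fourier transforms, because $v^k\in L^6$, $\nabla v^k\in L^2$ and $v\cdot\nabla v\in L^1(\T;L^{3/2})$. We may therefore apply $P$ pointwise and solve as in Section \ref{sec:fs}.
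\end{proof}

\begin{prop}\label{prop:energy}
We have $v\in L^2(G)$.
\end{prop}

\begin{proof}
Write $v=U+V$, where $U=\sum_{k\in\K}e^{i\eta_kt}\mathscr F^{-1}[\chi\widehat{v^k}]$.

We first show that $V\in L^2(G)$. The part of $v$ with Fourier transform $(1-\chi)\hat v$ is in $L^2(G)$, since $\nabla v$ is. For $k\notin\K$ we have $|m_{\eta_k}|\lesssim|k|^{-1}$ on $\supp\chi$. On that set,
\[
|\widehat{g^k}|\lesssim1+|k|\,\|v^k\|_{L^2(B_{4R_0})},
\]
while $\widehat{(v\cdot\nabla v)^k}$ is bounded in $L^3$, uniformly in $k$. By \eqref{fourier},
\[
\|\chi\widehat{v^k}\|_{L^2}\lesssim|k|^{-1}+\|v^k\|_{L^2(B_{4R_0})},
\]
which is square summable. Thus $V\in L^2(G)$, and $V\cdot\nabla v\in L^1(G)$.

Now let $k\in\K$. The transforms of $g^k$ and $(V\cdot\nabla v)^k$ are bounded on $\supp\chi$. By \eqref{mult}, they contribute to $U$ a function in $L^\infty(\T;L^2\cap L^\infty)$. Suppose that $U\in L^\infty(\T;L^s)$ with $\frac16\le\frac1s\le\frac5{12}$. Then $(U\cdot\nabla v)^k\in L^q$ with $\frac1q=\frac12+\frac1s$. Since $\chi m_{\eta_k}\in L^{12/5}$, the inequalities of H\"older and Hausdorff--Young give
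\[
U\in L^\infty(\T;L^{\tilde s}),\qquad\frac1{\tilde s}=\frac1s+\frac1{12}.
\]
The hypothesis holds for $s=6$. Four steps lead to $\tilde s=2$.
\end{proof}

For a tensor field $T$ let $(QT)_i=-\partial_l\Gamma_{ij}*T_{jl}$. We split $Q=Q^{\mathrm{res}}+Q^{\mathrm{reg}}$ according to the splitting of $\Gamma$. We know that $v\otimes v\in L^1(G)$ and $\nabla\Gamma\in L^1(G)+L^2(G)$. So \eqref{fourier} is equivalent to
\begin{equation}\label{rep}
v=\Gamma*g+Q(v\otimes v).
\end{equation}

\begin{lem}\label{lem:linear}
For $|x|\ge8R_0$ we have $\Gamma*g=W+Y+\Greg*g$, where $Y=\sum_{k\in\K}e^{i\eta_kt}Y^k$ and
\[
|Y^k(x)|\lesssim\|\nabla\Gamma^\flat_{\eta_k}(x-\cdot)\|_{H^3(B_{4R_0})},\qquad|\Greg*g|\lesssim|x|^{-3}.
\]
The time average of $\Greg*g$ decays faster than any power. Moreover, for large $R$,
\begin{equation}\label{lin}
\|\Gamma*g-W\|_{L^2(G_R)}\lesssim R^{-1/2},\qquad\|\Gamma*g-W\|_{L^\infty(G_R)}\lesssim R^{-4/3}.
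\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{lem:fourier}, $Y^k(x)$ is the pairing of $g^k$ with $\Gamma^\flat_{\eta_k}(x-\cdot)-\Gamma^\flat_{\eta_k}(x)$. Its bound follows from \eqref{g} and the inequalities of Poincar\'e and Sobolev.

By Lemma \ref{lem:reg}, for $|x|\ge1$ both $\partial_x^\alpha\Greg(\cdot,x)$ and its distributional time derivative are measures on $\T$ of total variation $O(|x|^{-3})$. The derivative includes the jump at $t=0$. Together with \eqref{g}, this bounds $\Greg*g$. The time average of $\Greg$ is $\Gamma_0-\Gamma_0^\flat$, which decays faster than any power. Finally, \eqref{lin} follows from \eqref{tail} and Fubini's theorem.
\end{proof}

\begin{lem}\label{lem:bounded}
If \eqref{serrin} holds, then $v\in L^\infty(G_S)$ for some $S$.
\end{lem}

\begin{proof}
Let $v\in L^r(G_S)$ with $5<r<\infty$ and $S$ large. By Lemmas \ref{lem:reg}, \ref{lem:res} and \ref{lem:linear}, the functions $\Gamma*g$, $Q^{\mathrm{res}}(v\otimes v)$ and $Q^{\mathrm{reg}}(1_{B_S}v\otimes v)$ belong to $(L^2\cap L^\infty)(G_{2S})$. By Young's inequality, $Q^{\mathrm{reg}}(1_{B^S}v\otimes v)\in L^{\tilde r}(G)$ for all $\tilde r\in[r,\infty]$ with $\frac1{\tilde r}>\frac2r-\frac15$. Thus \eqref{rep} gives $v\in L^{\tilde r}(G_{2S})$. Since $\frac1r<\frac15$, finitely many repetitions lead to $\tilde r=\infty$.
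\end{proof}

\section{The fixed-point problem}\label{sec:fp}

In this section we assume \eqref{serrin} and prove \eqref{decay}. We begin with the mapping properties of $Q$.

\begin{lem}\label{lem:Q}
With all norms taken over $G$,
\begin{gather}
\|Q(w\otimes z)\|_{L^q}\lesssim\big(\|w\|_{L^2}+\|w\|_{L^6}\big)\|z\|_{L^q},\qquad q\in\{2,\infty\},\label{Q1}\\
\|QT\|_{L^2}\lesssim\|T\|_{L^{4/3}}+\|T\|_{L^2},\qquad\|QT\|_{L^\infty}\lesssim\|T\|_{L^2}+\|T\|_{L^\infty}.\label{Q2}
\end{gather}
If $R\ge2$ and $T$ vanishes in $G_{R/2}$, then
\begin{equation}\label{Q3}
\|QT\|_{L^2(G_R)}\lesssim R^{-1/2}\|T\|_{L^1(G)},\qquad\|QT\|_{L^\infty(G_R)}\lesssim R^{-4/3}\|T\|_{L^1(G)}.
\end{equation}
\end{lem}

\begin{proof}
We have $\nabla\Gres\in L^2(G)$ and $\nabla\Greg\in L^1(G)\cap L^{6/5}(G)$. Young's inequality therefore gives \eqref{Q1} and \eqref{Q2}, except for the bound $\|Q^{\mathrm{res}}T\|_{L^2}\lesssim\|T\|_{L^{4/3}}$. That bound follows from $|\xi|\chi m_{\eta_k}\in L^4$ and the Hausdorff--Young inequality. In \eqref{Q3} only the values of $\nabla\Gamma$ on $G_{R/2}$ enter, and these are controlled by \eqref{tail} and Lemma \ref{lem:reg}.
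\end{proof}

\begin{rem}\label{rem:examples}
Let $f\in C_0^\infty(G)^3$ be small. By \eqref{Q1}, the equation $u=\Gamma*f+Q(u\otimes u)$ has a solution in $(L^2\cap L^\infty)(G)$. The bound $|m_\eta|\le|\xi|^{-2}$ gives $\nabla u\in L^2(G)$. Outside a ball containing the support of $f$, this is a weak solution that satisfies \eqref{serrin}, and its net force is $F=\int f\dd x$.
\end{rem}

Let $S\ge8R_0$ be so large that $v$ is bounded in $G_S$. By Proposition \ref{prop:energy},
\[
\varepsilon_S:=\|v\|_{L^2(G_S)}+\|v\|_{L^6(G_S)}\to0\qquad\text{as }S\to\infty .
\]
By \eqref{rep}, the restriction of $v$ to $G_S$ solves the linear equation
\begin{equation}\label{fp}
z=\mathcal A_Sz+\mathcal H_S\qquad\text{in }G_S,
\end{equation}
where
\[
\mathcal A_Sz=Q(1_{B^S}v\otimes z),\qquad\mathcal H_S=\Gamma*g+Q(1_{B_S}v\otimes v).
\]
We study \eqref{fp} in $\mathcal Y_S=(L^2\cap L^\infty)(G_S)$ and in the smaller Banach space $\mathcal X_S$ with norm
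\[
\|z\|_{\mathcal X_S}=\sup_{R\ge S}\Big[(R/S)^{1/6}\|z\|_{L^2(G_R)}+(R/S)\,\|z\|_{L^\infty(G_R)}\Big].
\]

\begin{prop}\label{prop:fp}
For large $S$, the restriction of $v$ to $G_S$ belongs to $\mathcal X_S$. In particular, \eqref{decay} holds.
\end{prop}

\begin{proof}
By \eqref{Q1}, $\mathcal A_S$ has norm at most $C\varepsilon_S$ on $\mathcal Y_S$. Here and below, $C$ does not depend on $S$. The same inequality controls the range $S\le R\le2S$ in $\|\mathcal A_Sz\|_{\mathcal X_S}$. For $R\ge2S$ we split $1_{B^S}v\otimes z$ at radius $R/2$. Applying \eqref{Q3} to the inner part and \eqref{Q1} to the outer part, we get
\begin{align*}
\|\mathcal A_Sz\|_{L^2(G_R)}&\le C\varepsilon_S\big(R^{-1/2}\|z\|_{L^2(G_S)}+\|z\|_{L^2(G_{R/2})}\big),\\
\|\mathcal A_Sz\|_{L^\infty(G_R)}&\le C\varepsilon_S\big(R^{-4/3}\|z\|_{L^2(G_S)}+\|z\|_{L^\infty(G_{R/2})}\big).
\end{align*}
Hence $\mathcal A_S$ also has norm at most $C\varepsilon_S$ on $\mathcal X_S$. Fix $S$ so large that both norms are at most $\frac12$.

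We have $\mathcal H_S=v-\mathcal A_Sv\in\mathcal Y_S$. For large $R$, the estimates \eqref{tail}, \eqref{lin} and \eqref{Q3} give $\|\mathcal H_S\|_{L^2(G_R)}\lesssim R^{-1/6}$ and $\|\mathcal H_S\|_{L^\infty(G_R)}\lesssim R^{-1}$. Thus $\mathcal H_S\in\mathcal X_S$, and \eqref{fp} has a solution in $\mathcal X_S$ by the contraction principle. The solution is unique in the larger space $\mathcal Y_S$, which contains $v$. So the two coincide.
\end{proof}

\section{Conclusion of the proofs}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Part (a) follows from Proposition \ref{prop:energy}, and \eqref{decay} from Proposition \ref{prop:fp}. For large $R$ let $T_R=1_{B^{R/2}}v\otimes v$. Interpolation in \eqref{decay} gives
\begin{equation}\label{TR}
\|T_R\|_{L^q(G)}\lesssim R^{-2+\frac5{3q}},\qquad1\le q\le\infty .
\end{equation}
By \eqref{Q2}, $\|QT_R\|_{L^2}\lesssim R^{-3/4}$ and $\|QT_R\|_{L^\infty}\lesssim R^{-7/6}$. The term $Q(v\otimes v-T_R)$ is estimated by \eqref{Q3}. Together with \eqref{rep} and \eqref{lin}, this proves \eqref{rem}. The lower bound for $W$ follows from Lemma \ref{lem:lower} and Parseval's identity in time.
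\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:liouville}]
By Theorem \ref{thm:general}(a), $u\in L^2(\T;H^1(\R^3))$. In both cases it follows that $u\in L^4(G)$. The equation then shows that $\partial_tu$ is square integrable in time, with values in the dual of the solenoidal subspace of $H^1$. We may thus test with $u$. The Coriolis, drift and convective terms vanish, and so does the time derivative after integration over $\T$. Hence $\nabla u=0$, and $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:column}]
By Lemma \ref{lem:column}, $\nabla\Gamma_0^\flat\in L^{4/3}(\R^3)$. Averaging \eqref{rep} in time and using Lemmas \ref{lem:column} and \ref{lem:linear}, we find
\begin{equation}\label{mean}
v^0=\Gamma^*F^0+O(\varrho^{-4})+\big(Q(v\otimes v)\big)^0 .
\end{equation}
Let $|x|=2R$. By \eqref{Q3}, $Q(v\otimes v-T_R)=O(R^{-4/3})$ at $x$. By \eqref{TR},
\[
|(QT_R)^0|\lesssim\|T_R\|_{L^4}+\|T_R\|_{L^\infty}\lesssim R^{-19/12}.
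\]
Since $\varrho^{-4}\lesssim|x|^{-4/3}$ for large $|x|$, this proves \eqref{col1}.

Now let $\per<2\pi$; a steady flow may be given any such period. Then $\K=\{0\}$ and $\Gres=\Gamma_0^\flat$. As $\varrho\lesssim|x|$ for large $|x|$, we have $|\nabla\Gamma|\lesssim\varrho^{-4}$ there. Suppose that $|v|\lesssim\varrho^{-a}$ near infinity, which by \eqref{decay} is true for $a=1$. For large $R=\varrho(x)$, let $T$ be the restriction of $v\otimes v$ to $\{\varrho(y)>R/2\}$. Since $v\in L^2(G)$, we have $\|T\|_{L^4}\lesssim R^{-3a/2}$. The triangle inequality for $\varrho$ now gives
\begin{equation}\label{boot}
|Q(v\otimes v)(t,x)|\lesssim R^{-4}\|v\|_{L^2}^2+\|T\|_{L^4}+\|T\|_{L^\infty}\lesssim R^{-4}+R^{-3a/2}.
\end{equation}
Moreover, $\Gamma*g=O(\varrho^{-3})$. So \eqref{rep} allows us to replace $a$ by $\min\{3,3a/2\}$, and three steps lead to $a=3$. Then \eqref{mean} and \eqref{boot} give the first part of \eqref{col2}.

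Put $w=v-v^0$ and $M(R)=\|w\|_{L^\infty(G_R)}$. Since $\Gres$ does not depend on time,
\[
w=O(|x|^{-3})+Q^{\mathrm{reg}}\big(v\otimes v-(v\otimes v)^0\big).
\]
On $G_{R/2}$, the argument of $Q^{\mathrm{reg}}$ is bounded by $CR^{-1}M(R/2)$. By Lemma \ref{lem:reg}, the rest of it contributes $O(R^{-4})$ on $G_R$. Hence
\[
M(R)\lesssim R^{-3}+R^{-1}M(R/2).
\]
Starting from $M(R)\lesssim R^{-1}$, two iterations give $M(R)\lesssim R^{-3}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:drag}]
By Theorem \ref{thm:general}(a), $u\in H^1(\Omega)$. Let $\varphi\in C_0^\infty(\R^3)$ be solenoidal and equal to $b$ near $\mathscr B$. Then $u-\varphi$ is solenoidal and has zero trace. It is therefore an $H^1$-limit of solenoidal fields in $C_0^\infty(\Omega)$; see \cite[Section III.4]{Galdi}. Using it as a test function, we obtain
\[
\mathcal F\cdot b=\int_\Omega|\nabla u|^2\dd x+\frac12\int_\Omega(b-u)\cdot\nabla|u|^2\dd x .
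\]
The last integral vanishes, because $b-u$ is solenoidal and zero on $\partial\Omega$. Also, $F\cdot b=\mathcal F\cdot b$, and $\nabla u\ne0$ since $b\neq0$. In particular $F\ne0$, so the two-sided bound follows from Theorem \ref{thm:general}(b). If $b=\lambda e_3$, then $F_3=\|\nabla u\|_{L^2}^2/\lambda$. Steady weak solutions are smooth in $\Omega$, so \eqref{col1} may be evaluated on the axis. With \eqref{axis}, this gives \eqref{upstream}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
For $\gamma\in(0,1)$ let $\Sigma_\gamma=\{|x_h|\ge\gamma|x|\}$. We have $\Gamma^\flat_{-\eta}=\overline{\Gamma^\flat_\eta}$ and $F^{-k}=\overline{F^k}$. Lemmas \ref{lem:column}, \ref{lem:cone} and \ref{lem:linear} thus show that, in $\Sigma_\gamma$,
\[
W=O(|x|^{-4/3}),\qquad\Gamma*g-W=O(|x|^{-5/3}).
\]
Suppose that $|v|\lesssim|x|^{-a}$ near infinity in every $\Sigma_\gamma$, which is true for $a=1$. Let $x\in\Sigma_\gamma$ with $R=|x|$ large. We split the spatial integration in $Q(v\otimes v)(t,x)$ into three regions.

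If $|y|<\gamma R/2$, then $|x_h-y_h|\ge\gamma R/2$. By Lemmas \ref{lem:reg}, \ref{lem:column} and \ref{lem:cone}, $|\nabla\Gamma(\cdot,x-y)|\lesssim R^{-5/3}$. Since $v\in L^2(G)$, this region contributes $O(R^{-5/3})$.

If $|y|\ge\gamma R/2$ and $|x-y|\ge\gamma R/2$, then $|\nabla\Gamma(\cdot,x-y)|\lesssim R^{-4/3}$. By \eqref{decay}, the integral of $|v|^2$ over this region is $O(R^{-1/3})$. The contribution is again $O(R^{-5/3})$.

If $|x-y|<\gamma R/2$, then $y\in\Sigma_{\gamma/3}$ and $|y|\ge R/2$. By \eqref{Q1} and \eqref{decay}, this region contributes $O(R^{-a-1/6})$.

Altogether, $v-W=O(|x|^{-5/3}+|x|^{-a-1/6})$ in every $\Sigma_\gamma$. We may therefore raise $a$ from $1$ to $7/6$, and then to $4/3$. With this last value,
\[
u=W+O(|x|^{-3/2})\qquad\text{in }\Sigma_\gamma .
\]
The term $k=0$ of $W$ is $O(|x|^{-3})$ in $\Sigma_\gamma$. The wave cones of different positive harmonics meet only at the origin. Parts (ii) and (iii) of Lemma \ref{lem:cone} now give both assertions.
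\end{proof}

\end{document}
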